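\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\title{Hypersurfaces without closed characteristics are dense in
  symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\A}{{\mathbb{A}}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\id}{{\rm id}}
\newcommand{\inn}{{\rm int\,}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Cal}{{\rm Cal}}
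\newcommand{\ind}{{\rm ind}}
\newcommand{\sg}{{\rm sg}}

\begin{document}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a closed connected orientable hypersurface in a symplectic
$4$-manifold $(W,\Om)$. If $M$ is stable, then much is known about it:

(1) Its stable Hamiltonian structure can be deformed to one supported
by an open book (Cieliebak--Volkov~\cite{CV2}).

(2) Unless it is a torus bundle, $M$ carries a closed characteristic
(Hutchings--Taubes~\cite{HT}).

(3) If $[\Om|_M]$ is a multiple of a rational class, then $M$ is a
$C^\infty$-limit of hypersurfaces whose closed characteristics are
dense (Cardona--Edtmair--Prasad~\cite{CEP}).

Without stability, there are two results in the opposite direction:

(4) Every closed $3$-manifold has a nonsingular volume preserving flow
of class $C^\infty$ with finitely many closed orbits, and one of class
$C^1$ with none (G.~Kuperberg~\cite{KuG}).

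(5) If $M$ has only {\em finitely many} closed characteristics, then
it is a $C^0$-limit of $C^2$-hypersurfaces which have none
(Ginzburg--G\"urel~\cite{GG}).

The finiteness hypothesis in (5) also appears in the higher
dimensional theorems of Ginzburg~\cite{Gin} and Herman~\cite{Her}. The
reason is that closed orbits are destroyed by plugs, and a volume
preserving plug traps only a set of measure zero (see~\cite{KuG}
and~\cite[Section 4.7]{BR}). It is thus of no use against a horseshoe
or a twist region. This leaves open whether the dynamics of a typical
hypersurface, or of an Anosov one, forces closed characteristics on
all hypersurfaces near it. We show that it never does. All manifolds
and hypersurfaces below are of class $C^\infty$.

\begin{theorem}\label{thm:main}
Every closed orientable hypersurface in a symplectic $4$-manifold can
be moved by an arbitrarily $C^0$-small isotopy to a smooth
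hypersurface without closed characteristics.
\end{theorem}

The main step is a more general flexibility statement. A $C^0$-small
isotopy can erase the given dynamics and replace it by that of any
surface map.

\begin{theorem}\label{thm:universal}
Let $M$ be a closed connected orientable hypersurface in a symplectic
$4$-manifold, and $f$ an area preserving diffeomorphism of a closed
connected surface $\Sigma$. Then an arbitrarily $C^0$-small isotopy
moves $M$ to a smooth hypersurface $M'$ with the following properties.
\begin{enumerate}
\item There are a disc $E\subset M'$ transverse to the characteristics
  and a piecewise smooth area preserving injection $e:\Sigma\to E$
  such that almost every characteristic meets $e(\Sigma)$, and the
  first return map to $e(\Sigma)$ equals $efe^{-1}$ almost everywhere.
\item If $f$ has finitely many periodic points, then $M'$ has finitely
  many closed characteristics.
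\end{enumerate}
\end{theorem}

{\bf Definitions. }
A {\em Hamiltonian structure} on an oriented $3$-manifold is a nowhere
vanishing closed $2$-form $\om$, for example $\Om|_M$. Its {\em
characteristics} are the oriented leaves of $\ker\om$. It is {\em
stable} if some $1$-form $\lambda$ satisfies $\lambda\wedge\om>0$ and
$\ker\om\subset\ker d\lambda$. As in~\cite{CV1}, a {\em homotopy} of
Hamiltonian structures has constant cohomology class. ``Area
preserving'' always refers to an area form. An isotopy is {\em
$\eps$-small} if it is smooth and keeps each point within distance
$\eps$ of its initial position.

Every Hamiltonian structure on a closed manifold is induced on a
hypersurface in its symplectization~\cite{CV1}. So
Theorem~\ref{thm:main} has the following intrinsic consequence.

\begin{corollary}
Every Hamiltonian structure on a closed oriented $3$-manifold is
homotopic to a smooth one without closed characteristics.
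\end{corollary}

\begin{example}
Let $f$ be a minimal translation of $T^2$. Then the hypersurface $M'$
in Theorem~\ref{thm:universal} is ergodic, i.e.~each measurable union
of characteristics has zero or full measure. Hence {\em ergodic
hypersurfaces with finitely many closed characteristics are
$C^0$-dense} among closed connected orientable ones. Near the round
sphere, ergodic hypersurfaces were found by Katok~\cite{Kat}.
\end{example}

We do not claim that the hypersurfaces in Theorem~\ref{thm:main} are
ergodic. The $C^0$-topology in that theorem cannot be replaced by the
$C^1$-topology: a hypersurface $C^1$-close to the round sphere is
starshaped, and so has a closed characteristic~\cite{Rab}.

\medskip

{\bf Sketch of proof. }
We modify $M$ in a flow box over a large transverse disc. Besides
Hamiltonian diffeomorphisms of the disc, such modifications can
produce certain discontinuous maps, which we call slips, at the cost
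of two closed characteristics each (Section~\ref{sec:slips}). This
refines the twisted plug of~\cite{KuG}.

Let $\GG$ be the group generated by these two kinds of maps. The
height of the box required for an element of $\GG$ is measured by an
analogue of Hofer's norm. The central observation is that this norm
{\em vanishes identically} (Section~\ref{sec:cut}). So each element of
$\GG$ is produced by a $C^0$-small isotopy.

Next we show that the return map to a disc meeting all characteristics
always lies in $\GG$ (Section~\ref{sec:return}). The obstruction to
this is a homotopy invariant of the Hamiltonian structure, and it can
be computed on an open book. We can therefore cancel the return map
and substitute another one, which gives Theorem~\ref{thm:universal}.

To remove the finitely many remaining closed characteristics we need a
smooth version of the plug in~\cite{GG}. Lacking a published
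reference, we construct one in Section~\ref{sec:plug}, by the
self-insertion method of K.~Kuperberg~\cite{KuK}. The pieces are put
together in Section~\ref{sec:proof}.

\section{Boxes with discontinuous holonomy}\label{sec:slips}

Let $F$ be an open surface with area form $\sigma$. We give
$F\times\R^2$, with coordinates $(y,z,s)$, the symplectic form
$\sigma+ds\wedge dz$. The hypersurface $\{s=0\}$ is called {\em flat}.
Its characteristics are the $z$-lines. A {\em box over $F$} is the
image of the flat hypersurface under a compactly supported isotopy.

The characteristic of a box which comes from $z=-\infty$ over $y\in F$
{\em enters at $y$}. If it goes to $z=+\infty$ over $y'$, then it {\em
leaves at $y'$}, and $y\mapsto y'$ is the {\em holonomy}. Otherwise
$y$ is {\em trapped}. A {\em plug} is a box whose holonomy is the
identity wherever it is defined. For example, the graph $s=H(y,z)$ of
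a compactly supported function is a box. Its holonomy is the
Hamiltonian diffeomorphism generated by $H$, with $z$ as time.

Let $D\subset\R^2$ be an open round disc and $S^1=\R/\Z$. A {\em
letter} in $D$ is one of the following.
\begin{itemize}
\item A Hamiltonian diffeomorphism, given with a compactly supported
  Hamiltonian $H:D\times[0,1]\to\R$. Its {\em size} is $\max|H|$.
\item A {\em slip}. This is given by an annulus
  $S^1\times(-c,c)\subset D$ on which $\sigma=dh\wedge d\theta$, and a
  continuous compactly supported function $a:(-c,c)\to\R$ which is
  smooth on $(-c,0]$ and on $[0,c)$. The slip is the map
  $(\theta,h)\mapsto(\theta-a'(h),h)$, extended by the identity. It is
  left undefined on its {\em circle} $\{h=0\}$, even if $a=0$. Its
  {\em size} is $\max|a|$.
\end{itemize}
A {\em word} is a finite composition of letters, and its size is the
sum of their sizes. This section establishes the following result.

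\begin{proposition}\label{prop:box}
For each word $w$ in $D$ of size less than $\eps$ there is a box over
$D$, obtained from the flat one by a $3\eps$-small isotopy supported
in $\{0<z<1\}$, with the following properties.
\begin{enumerate}
\item A point $y$ is trapped iff $w(y)$ is undefined, and the holonomy
  is $w$.
\item There are finitely many closed characteristics, and almost every
  characteristic both enters and leaves.
\end{enumerate}
\end{proposition}

We use hypersurfaces $S^1\times S$, where $S$ is a surface in
$(h,z,s)$-space and the symplectic form is
$dh\wedge d\theta+ds\wedge dz$. The function $h$ is constant on their
characteristics. The circle over a critical point of $h|_S$ is a
closed characteristic. All other characteristics project to regular
level curves of $h|_S$.

Let $c_h$ be a family of regular level curves, which are either closed
or have endpoints with fixed $z$-coordinates. Parametrize them by
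$r\in[0,1]$ and write $ds\wedge dz=b\,dh\wedge dr$ on $S$. The
symplectic form restricts to $dh\wedge(d\theta+b\,dr)$. So along a
characteristic over $c_h$ the angle $\theta$ changes by
\begin{equation}\label{eq:twist}
   -\int_0^1b\,dr=-\frac{d}{dh}\int_{c_h}s\,dz.
\end{equation}

A smooth function $a(h)$, defined for small $h\neq0$, is {\em
admissible} if $(h\p_h)^ja=O(|h|^{1/2})$ for all $j\geq0$. We then set
$a(0)=0$. Fix an even cutoff function $\chi$ which is supported in
$(-1,1)$, equals $1$ near $0$, and is nonincreasing on $[0,1]$. Put
$\chi_\delta(h):=\chi(h/\delta)$.

\begin{lemma}\label{lem:pair}
Suppose that $S$ is a smooth graph $s=u(h,z)$ in a neighbourhood $U$
of a point $q\in S$ with $h(q)=0$. Let $a$ be admissible. Then for all
small $\delta>0$ an isotopy supported in $U$ changes this graph into a
smooth surface $s=u+G$, where $G(h,z)$ is a continuous compactly
supported function such that
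$$
   G(0,z)=0,\qquad \int G(h,z)\,dz=\chi_\delta(h)a(h).
$$
The function $G$ is smooth except at two points of $\{h=0\}$, and
these are the only critical points of $h$ on the new graph.
\end{lemma}

\begin{proof}
Let $r^2=x^2+z^2$ and $H(x,z):=xe^{-1/r^2}$. Then $\p_xH>0$ except at
the origin, where $dH=0$. So the equation $H(x,z)=h$ has a unique
solution $x=\xi(h,z)$. It is continuous, smooth away from the origin,
and zero for $h=0$. Let $\psi(h,z)$ be a cutoff function with small
support which equals $1$ near the origin. Pick $\beta$ supported in
$(-1,1)$ with integral $1$, and set
$$
   g(h,z):=\chi_\delta(h)a(h)\,\ell\,\beta(\ell z),\qquad
   \ell:=\log(1/|h|).
$$
Extended by zero to $h=0$, this function is continuous, and smooth
away from the origin. Its support and its supremum shrink to zero with
$\delta$. For two distinct values $z_1,z_2$ near $z(q)$ define
$$
   G(h,z):=(\psi\xi+g)(h,z-z_1)-(\psi\xi)(h,z-z_2),
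$$
with $\psi$ and $\delta$ chosen so that the two terms have disjoint
supports and the modification stays in $U$. The integral of $G$ is as
required.

We claim that $g(H(x,z),z)$ is smooth and vanishes to infinite order
at the origin. On either side of $h=0$, all derivatives of $g$ with
respect to $(\ell,z)$ are $O(e^{-\ell/4})$, because $a$ is admissible.
For $h=H(x,z)$ and $r\leq1/2$ we have
$\ell=r^{-2}-\log|x|\geq r^{-2}$. On the support of $g$ this gives
$|z|\leq1/\ell\leq r^2$, and hence $|x|\geq r/2$. So each derivative
of $\ell$ with respect to $(x,z)$ is bounded there by a power of
$1/r$, and the claim follows from the chain rule.

Near the first singular point the graph is parametrized by
$$
   (x,z)\mapsto\bigl(H,\ z_1+z,\ u(H,z_1+z)+x+g(H,z)\bigr),
   \qquad H=H(x,z).
$$
This is a smooth immersion, and $h$ has a critical point at the
origin. The second point is treated in the same way. To obtain the
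isotopy, first scale $g$ to zero. Then replace $H$ by $H+\tau x$,
$\tau\in[0,1]$, which makes $G$ smooth. Finally scale $G$ to zero. The
above parametrization shows that this family of surfaces is smooth.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:box}]
Decompose the function defining a slip as
\begin{equation}\label{eq:split}
   a=\bigl((1-\chi_\delta)a+\chi_\delta a(0)\bigr)
   +\chi_\delta\bigl(a-a(0)\bigr).
\end{equation}
The first summand is a smooth Hamiltonian of size at most $\max|a|$.
The second one defines a slip whose size tends to zero with $\delta$,
and $a-a(0)$ is admissible.

Assign to the letters of $w$, in order, disjoint closed intervals in
$\{0<z<1\}$, each of length greater than $1/\eps$ times the size of
the letter. After reparametrizing time, each Hamiltonian letter and
each first summand in~\eqref{eq:split} is realized over its interval
by a graph with $|s|<2\eps$. In the flat gap following the interval of
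a slip, apply Lemma~\ref{lem:pair} to $a-a(0)$, with $U$ so small that
the resulting $S^1$-invariant isotopy is $\eps$-small.
By~\eqref{eq:twist} this realizes the second summand. It traps exactly
the circle $\{h=0\}$ and creates two closed characteristics.

A characteristic which fails to enter or to leave lies, in one of
these gaps, on the cylinder $\{h=0\}$. Such characteristics form a
null set, and those not lying over a critical point are asymptotic to
a closed one. This proves (i) and (ii).
\end{proof}

\section{Cutting and pasting with small words}\label{sec:cut}

A subset of a surface is {\em thin} if it lies in a finite union of
compact smooth embedded arcs. In this section and the next, sets and
maps are considered modulo thin sets.

A {\em polygon} is a relatively compact subset of a surface with area
form which, near each point of the surface, is a Boolean combination
of finitely many sets $\{u\geq0\}$ with $u$ smooth and $du\neq0$. No
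transversality between these sets is required. A {\em piecewise
embedding} of a polygon is an injection given by a finite partition
into polygons and, for each piece, an area preserving embedding of a
neighbourhood of its closure. Such maps can be composed and inverted,
and they preserve polygons and thin sets. Every polygon embeds
piecewise in $\R^2$. An {\em automorphism} of a polygon is a piecewise
embedding onto itself.

Let $\FF$ be the group of automorphisms of polygons in $\R^2$,
extended by the identity. The words in $D$ form a subgroup $\GG(D)$,
and we put $\GG:=\bigcup_D\GG(D)$. We will prove the following two
statements.

\begin{proposition}\label{prop:normal}
Every piecewise embedding of a planar polygon into $\R^2$ extends to
an element of $\GG$. The subgroup $\GG\subset\FF$ is normal, and
$K:=\FF/\GG$ is abelian.
\end{proposition}

\begin{theorem}\label{thm:zero}
Every element of $\GG(D)$ is represented by words in $D$ of
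arbitrarily small size.
\end{theorem}

We use some standard consequences of Moser's argument
(see~\cite{MS}). Compact smooth discs of equal area are isomorphic.
The group $\Ham(D)$ of compactly supported Hamiltonian diffeomorphisms
contains all compactly supported area preserving diffeomorphisms of
$D$. An area preserving embedding into $D$ of finitely many disjoint
compact discs in $D$ extends to an element of $\Ham(D)$.

Three piecewise embeddings $e_1,e_2,e_3:A\to\R^2$ with disjoint images
determine a {\em $3$-cycle} $(e_1,e_2,e_3)\in\FF$, which permutes the
points $e_1(x),e_2(x),e_3(x)$ cyclically. As in the theory of
topological full groups~\cite{Nek}, we obtain $3$-cycles as
commutators.

\begin{lemma}\label{lem:cycle}
All $3$-cycles belong to $\GG$.
\end{lemma}

\begin{proof}
Call a {\em half-plane} the closed region on one side of the graph of
a smooth function over one of the coordinate axes. Cutting along a
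fine grid, we may assume that $A$ is an intersection of half-planes
$U_1,\dots,U_m$, and that the $e_i$ extend to smooth area preserving
embeddings of a compact disc $A^+\supset A$. Choose an open round disc
$B$ containing $A^+$ and the $e_i(A^+)$, and so large that some
$g_1\in\Ham(B)$ moves $A^+$ off all four of these discs.

{\bf Step 1. }
We construct $t\in\GG$ with $t|_A=\id$ and
$t(B\setminus A)\cap B=\emptyset$. For a half-plane
$U=\{y_2\leq\gamma(y_1)\}$ and $L>0$, consider the map which is the
identity on $U$ and
$$
   (y_1,y_2)\mapsto\bigl(y_1+L,\ y_2+\gamma(y_1+L)-\gamma(y_1)\bigr)
$$
outside $U$. On any bounded set it agrees with a slip: close up a
large rectangle in the coordinates $(y_1,y_2-\gamma(y_1))$ to an
embedded annulus. The other types of half-planes are analogous.

Apply such maps successively for $U_1,\dots,U_m$. At each stage take
$L$ greater than the diameter of the union of $B$ and its current
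image. Points of $A$ are never moved. A point of $B\setminus A$ is
moved at least once, and after its last move it lies outside $B$. So
the composition $t$ is as required.

{\bf Step 2. }
Put $g_2:=tg_1t^{-1}$. The maps $g_1$ and $g_2$ are supported in $B$
and $t(B)$, respectively. These sets intersect in $A$, and both maps
move $A$ off itself. It follows that
$$
   g_1g_2g_1^{-1}g_2^{-1}=(\id_A,g_1|_A,g_2|_A).
$$
Conjugate this by an element of $\Ham(B)$ which equals $e_i$ on $A^+$
and the identity on $g_1(A^+)$. Since $g_2(A)$ lies outside $B$, we
get $(e_i,g_1|_A,g_2|_A)\in\GG$ for $i=1,2,3$. These three elements
generate the alternating group on five disjoint copies of $A$, which
contains $(e_1,e_2,e_3)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Let $e:A\to\R^2$ be a piecewise embedding. Choose translations $u,v$
of $A$ whose images are disjoint from each other and from
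$A\cup e(A)$. Then $(u,e,v)\circ(\id_A,u,v)\in\GG$ extends $e$.

Consequently, for $g\in\GG$ and $f\in\FF$ some $f'\in\GG$ agrees with
$f$ on a disc containing the support of $g$. Then
$fgf^{-1}=f'gf'^{-1}\in\GG$. Finally, any two elements of $\FF$
commute after one of them has been conjugated by a suitable
Hamiltonian diffeomorphism.
\end{proof}

Let $P$ be an automorphism of a polygon $X$. We embed $X$ piecewise in
$\R^2$ and define the {\em index} $\ind(P)\in K$ as the class of the
resulting element of $\FF$. By Proposition~\ref{prop:normal} it does
not depend on the embedding. It is additive under compositions and
disjoint unions. (Compare the abelianizations of scissors automorphism
groups in~\cite{KLMMS}.) Let $\sg(X)\in K$ be the index of the map
exchanging two copies of $X$. It is additive in $X$, and $2\,\sg(X)=0$.

\begin{lemma}\label{lem:index}
\begin{enumerate}
\item $\sg(X)=0$ if $X$ is a square or a compact surface with smooth,
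  possibly empty, boundary.
\item Suppose that each point of $X$ reaches a polygon $X_1\subset X$
  in a bounded number of iterations of $P$. Then the first return map
  $P_1$ to $X_1$ satisfies $\ind(P)=\ind(P_1)+\sg(X\setminus X_1)$.
\item Rotations of a disc and smooth shears
  $(\theta,h)\mapsto(\theta+\tau(h),h)$ of a compact annulus have
  index zero.
\item An area preserving diffeomorphism of a compact connected
  surface which is the identity near the boundary has index zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A square or a disc consists of two isomorphic halves. By a handle
decomposition, a connected surface with nonempty boundary is the union
of a smooth disc and further disjoint smooth discs, each of which
meets the first one in two smooth discs. Now use additivity. From a
closed surface, first remove a disc.

(ii) Partition $X$ into finitely many towers $A,P(A),\dots,P^{n-1}(A)$,
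where $A\subset X_1$ has return time $n$. Then $P$ is the cyclic shift
in each tower, followed by $P_1$. The cyclic shift is a product of
$n-1$ exchanges, so it contributes $(n-1)\,\sg(A)$.

(iii) Embed the disc or annulus as a round one centred at the origin.
Extended by the identity, the map is generated by a continuous,
piecewise smooth, compactly supported function of $\pi|y|^2$. So it is
a product of slips and a Hamiltonian diffeomorphism.

(iv) After composing with Dehn twists, the map is isotopic to the
identity relative to the boundary, and the isotopy can be taken area
preserving. Composing further with shears supported in annuli, we make
the flux vanish. The map is then Hamiltonian, and hence a product of
diffeomorphisms supported in discs~\cite{Ban}. So all factors are
compactly supported in open discs or annuli. After embedding these in
the plane, each factor lies in some $\Ham(D)$.
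\end{proof}

The next proof combines permutations of small squares, as in Katok's
Basic Lemma~\cite{Kat}, with the commutator argument of Eliashberg and
Polterovich~\cite{EP}.

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $\|g\|$ be the infimum of the sizes of words in $D$ representing
$g\in\GG(D)$. This is a pseudo-norm. It is invariant under conjugation
by $\Ham(D)$, which takes letters to letters of the same size.
By~\eqref{eq:split} the subgroup $\Ham(D)$ is dense. Hence the
pseudo-norm is invariant under all conjugations, and
$$
   \GG_0:=\{g\in\GG(D)\mid\|g\|=0\}
$$
is a closed normal subgroup. It suffices to show that
$\Ham(D)\subset\GG_0$.

{\bf Step 1. }
Let $Q,Q'\subset D$ be closed squares with a common vertical side, and
let $v$ exchange them by translations. We show that $v\in\GG_0$.

By Lemma~\ref{lem:index}(i), the exchange of two adjacent unit squares
is represented by a word in some disc $D_0$, of some size $C$.
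Rescaling the plane by a factor $\delta$ multiplies sizes by
$\delta^2$. Consider any number of rescaled and translated copies of
this word, supported in disjoint discs in $D$. Their product has
pseudo-norm at most $C\delta^2$. Indeed, the copies of a Hamiltonian
letter form a single letter of the same size, and by~\eqref{eq:split}
the same holds for slips up to an arbitrarily small error.

Now divide $Q$ and $Q'$ into $N^2$ small squares each, of side
$\delta=O(1/N)$. In each row, number the squares of $Q$ and those of
$Q'$ starting from the common side. Let the $i$-th square of $Q$ pass
the $j$-th square of $Q'$ in round $i+j-1$. This writes $v$ as a
product of $2N-1$ rounds, each consisting of disjoint exchanges of
adjacent small squares. Each round splits into a number of families,
bounded independently of $N$, within which the copies of $D_0$ are
disjoint. For large $N$ these copies lie in $D$. Hence $v\in\GG(D)$
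and $\|v\|=O(N\cdot N^{-2})$, so $\|v\|=0$.

{\bf Step 2. }
Let $\phi,\psi\in\Ham(D)$ be noncommuting and supported in $\inn Q$.
Since $v\phi^{-1}v^{-1}$ is supported in $Q'$, we have
$[\phi,\psi]=[[\phi,v],\psi]\in\GG_0$. The kernel of the Calabi
homomorphism $\Cal:\Ham(D)\to\R$, given by integrating the Hamiltonian
over space and time, is simple by Banyaga's theorem~\cite{Ban}. So it
is contained in $\GG_0$, and on $\Ham(D)$ the pseudo-norm depends only
on $\Cal$.

{\bf Step 3. }
Centre $D$ at the origin and let $\rho=\pi|y|^2$. For small $b>0$ the
function $H=\max(b-\rho,0)$ generates a full turn of the disc
$\{\rho<b\}$, which is the identity. Write $H=H_1+H_2$ as a sum of
functions of $\rho$, where $H_1$ is smooth and $H_2$ is supported near
$\rho=b$, has integral zero, and is arbitrarily small. The
diffeomorphism generated by $H_1$ has Calabi invariant $b^2/2$. It is
inverse to the slip defined by $H_2$, so its pseudo-norm is at most
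$\max|H_2|$. By Step~2, the pseudo-norm therefore vanishes on
$\Cal^{-1}(b^2/2)$. These values of $\Cal$ generate $\R$, which
finishes the proof.
\end{proof}

\section{Return maps and open books}\label{sec:return}

Let $\om$ be a Hamiltonian structure on a closed connected oriented
$3$-manifold $M$. A {\em section} is a finite collection of compact
embedded surfaces, transverse to the characteristics and to each
other, which meets every characteristic arc of some fixed length. We
denote their abstract disjoint union by $X$ and give it the area form
$\om$. Sections consisting of small discs exist by compactness. By
Sard's theorem, two surfaces transverse to the characteristics become
transverse to each other when one of them is moved along the
characteristic flow for a generic small time.

The first return map $P_X$ is an automorphism of the polygon $X$.
Indeed, near a given point of $X$, the arcs of bounded length meet
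slight enlargements of the surfaces at finitely many smooth times
$t_i$. That the $i$-th intersection lies on the surface itself is a
condition $u_i\geq0$ with $du_i\neq0$. The order of the intersections
is given by the signs of the functions $t_i-t_j$, whose zeroes are
regular by transversality.

\begin{proposition}\label{prop:return}
For every Hamiltonian structure and every section $X$ we have
$\ind(P_X)=0$.
\end{proposition}

Given two sections $X,X'$, we can make them transverse and compare
both to $X\cup X'$. By Lemma~\ref{lem:index}(i) and (ii) we get
$\ind(P_X)=\ind(P_{X'})$. We denote this common value by $\ind(\om)$.

\begin{lemma}\label{lem:change}
Let $Q=F\times[0,1]\subset M$ be a flow box for $\om$, where $F$ is a
compact disc or annulus. Let $\om'$ be a Hamiltonian structure which
equals $\om$ outside a compact subset of $\inn Q$, and whose
characteristics are transverse to the slices $F\times\{z\}$. Then
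$\ind(\om')=\ind(\om)$.
\end{lemma}

\begin{proof}
The holonomy of $\om'$ across $Q$ is an area preserving diffeomorphism
$\phi$ of $F$ which is the identity near $\p F$. No characteristic is
contained in $Q$. So $\om$ has a section $X$ consisting of
$F\times\{0\}$ and small discs disjoint from $Q$. It is also a section
for $\om'$, with return map $P_X\circ\phi$. Now apply
Lemma~\ref{lem:index}(iv).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:return}]
{\bf Step 1. }
The index is constant along a homotopy $\om_t=\om_0+d\beta_t$. To see
this we break the homotopy into changes in flow boxes, a device also
used in~\cite{ES}. Fix $t_0$ and a partition of unity
$\rho_1,\dots,\rho_m$ in which each $\rho_i$ is supported in the
interior of a flow box of $\om_{t_0}$ over a disc. For $t$ near $t_0$
the forms
$$
   \om_{t_0}+d\bigl((\rho_1+\dots+\rho_i)(\beta_t-\beta_{t_0})\bigr),
   \qquad i=0,\dots,m,
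$$
are Hamiltonian structures close to $\om_{t_0}$. Consecutive ones are
related as in Lemma~\ref{lem:change}, for a slightly perturbed flow
box. Thus $\ind(\om_t)=\ind(\om_{t_0})$.

{\bf Step 2. }
The index depends only on the homotopy class of the oriented line
field $\ker\om$. A generic knot is nowhere tangent to $\ker\om$. It
then has a neighbourhood $S^1\times[-c,c]\times[0,1]$ on which
$\om=dh\wedge d\theta$. Add to $\om$ a form $b(h,z)\,dh\wedge dz$,
with $b$ supported in the interior of the rectangle. This changes
neither the homotopy class of the kernel nor, by
Lemma~\ref{lem:change}, the index. It adds to $[\om]$ an arbitrary
real multiple of the Poincar\'e dual of the knot. So finitely many
such changes lead to any cohomology class. By McDuff's
$h$-principle (\cite{McD}, see also~\cite{CV1}), two cohomologous
Hamiltonian structures with homotopic oriented kernels are homotopic.
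Hence the claim follows from Step~1.

{\bf Step 3. }
By the theorem of Lutz and Martinet (see~\cite{Gei}), each homotopy
class of oriented line fields contains the Reeb field of a positive
contact form $\alpha$. By Giroux's theorem~\cite{Gir} we may assume
that $\alpha$ is supported by an open book. After a further
deformation, $\alpha=T(r^2d\theta+(1-r^2)d\phi)$ near each binding
component, where $T>0$ is constant and the pages are
$\{\theta={\rm const}\}$; see~\cite[Section 2]{CV2}. There the Reeb
field is a multiple of $\p_\theta+\p_\phi$.

Take small invariant solid tori $\{r\leq r_0\}$ around the binding. As
a section for $d\alpha$, use a meridian disc in each of them, together
with the part of one page lying outside their interiors. On the discs
the return map is a rotation. On the truncated page it is an area
preserving diffeomorphism which rotates a collar of each boundary
circle. After composing with shears of the collars, it is the identity
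near the boundary. So $\ind(d\alpha)=0$ by Lemma~\ref{lem:index}(iii)
and (iv).
\end{proof}

\section{A plug without closed characteristics}\label{sec:plug}

This section is independent of the previous two. Its purpose is the
following tool.

\begin{proposition}\label{prop:plug}
There exists a plug over $\R^2$ which has a trapped point and no
closed characteristics.
\end{proposition}

We begin with a mirror symmetric plug with finitely many closed
characteristics, as in Wilson's construction~\cite{Wil}, and insert it
into itself. Kuperberg's argument~\cite{KuK} requires an inequality
near each closed orbit, which is at odds with preservation of area.
We therefore place all closed orbits in invariant solid tori, which
cannot be reached from the entrance. The inequality is then needed
only outside these tori, where it can be satisfied.

Let $\A:=S^1\times(-2,1)$, with coordinates $(\theta,h)$.

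\begin{lemma}\label{lem:V}
There exist a plug $V=S^1\times S$ over $\A$, flat for $|h|\geq1/2$
and with trapped set $\{h=0\}$, and a union $B\subset S$ of two
disjoint compact smooth discs, with the following properties.
\begin{enumerate}
\item The function $h|_S$ vanishes on $\p B$. It has finitely many
  critical points, all in $B$, and the circles over them are the only
  closed characteristics.
\item For each component of $B$ there is a smooth arc $c(h)\in S$,
  parametrized by $h\in[0,1)$, which starts on the boundary of this
  component and is otherwise disjoint from $B$. For $h>0$ the
  characteristic through $(\theta,c(h))$ enters at $(\theta,h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1. }
Start with the surface $s=h\psi(h,z)$, where $\psi\geq0$ is supported
in $\{|h|<1/4,\ |z|<1\}$ and equals $1$ near the origin. Near the
origin it is the graph $h=s$ over the $(z,s)$-plane. For small
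$\rho_0>0$ replace this graph by
$$
   h=s\,m(z^2+s^2),
$$
where $m$ is nondecreasing, $m(\rho)=\rho/\rho_0-1$ for
$\rho\leq3\rho_0/2$, and $m(\rho)=1$ for $\rho\geq3\rho_0$. Let $B_0$
be the part of the graph over $\{z^2+s^2\leq\rho_0\}$.

The function $h$ has four critical points, all nondegenerate. Two are
saddles, at the ends of the diameter $\{s=0\}$ of $B_0$, and there is
one extremum in each half of $B_0$. The other level curves in the open
halves are circles, which we call {\em inner}. On these halves $sh<0$.
Outside $B_0$ we have $sh\geq0$, and each level $h\neq0$ is a single
{\em outer} curve, which is a graph over the $z$-axis.

For $h>0$ let $a_{\rm out}(h)$ be the integral of $s\,dz$ over the
part $z\leq0$ of the outer curve. For $h\neq0$ let $a_{\rm in}(h)$ be
the area $|\oint s\,dz|$ enclosed by the inner circle, if there is
one. It tends to $a_0:=\pi\rho_0/2$ as $h\to0$.

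After subtraction of their limits at $0$, both functions are
admissible. Indeed, by~\eqref{eq:twist} their derivatives are sums of
functions smooth up to $h=0$ and contributions of the saddles. In
Morse coordinates with $h=xy$ the latter have the form
$$
   \int_{|h|/\kappa}^{\kappa}b(x,h/x)\,\frac{dx}{x}
$$
with $b$ smooth and $\kappa>0$ constant. This is $O(\log(1/|h|))$.
Applying $h\p_h$ yields an integral of the same form plus a function
smooth up to $h=0$, which proves admissibility. Since $ds\wedge dz$
vanishes nowhere on $B_0$, we also see that $|a_{\rm in}'|\to\infty$
as $h\to0$.

{\bf Step 2. }
We apply Lemma~\ref{lem:pair} at two points of $\p B_0$, one with
$s>0$ and $z<0$, and one with $s<0$. Near the first point the levels
$h>0$ are outer and the levels $h<0$ inner. Near the second point the
levels $h>0$ are inner. The lemma allows independent corrections for
the two signs of $h$. So we can make $a_{\rm out}$ constant near
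$h=0$, and replace $a_{\rm in}$ by
$$
   (1-\chi_\delta)a_{\rm in}+\chi_\delta\,(a_0-\varrho|h|),
$$
where $\varrho>4a_0$ is irrational. For small $\delta$ we have
$a_{\rm in}<a_0-\varrho|h|$ on $0<|h|\leq\delta$. Hence the new
function still has negative derivative with respect to $|h|$. The four
new critical points lie on $\p B_0$.

Now change the $h$-coordinate of the inner circles so that
$a_{\rm in}=a_0-\varrho|h|$ throughout both halves of $B_0$. This is a
smooth reparametrization of heights which is the identity near $h=0$.
The sign of $sh$ shows that the surface stays embedded in the process.
By~\eqref{eq:twist} the angle $\theta$ changes by $\pm\varrho$ around
each inner circle. So no closed characteristic lies over such a
circle.

{\bf Step 3. }
The function $a_{\rm out}$ is constant near $0$ and vanishes for
$h\geq1/4$. Adding a smooth graph in the flat part $\{z<-1\}$, we make
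it vanish for all $h>0$. By~\eqref{eq:twist}, the points with $z=0$ on
the outer curves $h>0$, together with their limit on $\p B_0$, then
form an arc as in (ii).

Finally, translate the surface so that it is flat for $z\geq-1$, and
replace its part $z>0$ by the image of its part $z<0$ under
$(h,z,s)\mapsto(h,-z,-s)$. Let $B$ be the union of $B_0$ and its
image. The integral of $s\,dz$ over each complete outer curve
vanishes, and points with $h=0$ are trapped. So we have a plug, and
the reflected arc also satisfies (ii).
\end{proof}

Let $\gamma_1,\dots,\gamma_k$ be the closed characteristics of $V$.
Choose $R$ such that $V$ is flat outside a compact subset of
$\A\times\inn\Delta$, where $\Delta:=[-R,R]^2$. The {\em segment over}
$y\in\A$ is $\{y\}\times[-R,R]\times\{0\}$. Fix disjoint closed arcs
$I,I'\subset S^1$ and distinct points
$\theta_1',\dots,\theta_k'\in\inn I'$, and put
$$
   \iota_j(t,p):=(\theta_j'-p,\,-t)\in\A,\qquad
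   -1<t\leq1,\quad |p|\leq\eta.
$$
Where convenient we extend $V$ flatly to $h\geq1$.

\begin{lemma}\label{lem:straight}
For small $\eta>0$ there is a Hamiltonian diffeomorphism $\Psi$ of
$\A\times\R^2$, with compact support in $\{\theta\in I'\}$, such that
the plug $V_1:=\Psi^{-1}(V)$ has the following properties.
\begin{enumerate}
\item $V_1$ is flat near the closure of ${\rm im}(\iota_j)\times\Delta$.
\item The segment over $\iota_j(0,0)$ lies on $\Psi^{-1}(\gamma_j)$.
\item If the segment over $\iota_j(t,p)$ lies on a characteristic
  which enters or leaves at a point $(\theta,h)$ with $\theta\in I$,
  then $t>|h|$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1. }
Let $\RR\subset V$ be the union of the characteristics which enter or
leave with $\theta\in I$. It is disjoint from the compact invariant
set $N:=S^1\times B$.

We choose arcs $\zeta_j:[-1,1]\to V$ with $\theta\in\inn I'$ as
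follows. Near $t=-1$ we set $\zeta_j(t)=(\iota_j(t,0),0,0)$. The arc
then runs in the flat part, with $\theta=\theta_j'$, to one of the
arcs $\{\theta_j'\}\times c$ of Lemma~\ref{lem:V}(ii). It follows that
arc into the component of $N$ containing $\gamma_j$, continues in
$\inn N$, and reaches $\gamma_j$ at $t=0$. If
$\gamma_j\subset\inn N$, it stays in $\inn N$ for $t>0$. If
$\gamma_j\subset\p N$, it crosses $\p N$ transversely at $t=0$. After
a generic perturbation the arcs are embedded, disjoint, and nowhere
tangent to the characteristics.

For $t<0$ the arcs avoid the closure of $\RR$. This holds also where
they enter $N$. There $h$ is regular, so by Lemma~\ref{lem:V}(ii) all
nearby characteristics outside $N$ enter and leave with $\theta$ close
to $\theta_j'$.

Thicken $\zeta_j$ to a thin band $e_j(t,p)$ transverse to the
characteristics, equal to $(\iota_j(t,p),0,0)$ near $t=-1$. If
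$\gamma_j\subset\p N$, arrange that near $\zeta_j(0)$ the band meets
$\p N$ in $\{t=0\}$. Then $h\circ e_j$ vanishes on $\{t=0\}$. By
shortening the part $t\geq0$ of the band and stretching its parameter,
we achieve $|h\circ e_j|\leq t/2$ for $t\in[0,1]$. Thus in all cases
\begin{equation}\label{eq:radius}
   e_j(t,p)\in\RR\quad\Longrightarrow\quad t>|h(e_j(t,p))|.
\end{equation}
Reparametrizing $p$ for each fixed $t$, we make the area form of the
band equal to $dt\wedge dp$.

{\bf Step 2. }
Use $\iota_j$ to introduce symplectic coordinates $(t,p,z,s)$ near the
{\em wall} $[-1,1]\times\{0\}\times\Delta$. We extend $e_j$ to a
symplectic embedding $\Xi$ of a neighbourhood of the wall, such that
$\Xi=\id$ near $t=-1$ and $\Xi^{-1}(V)=\{s=0\}$. This is done for all
$j$ at once, with disjoint images in $\{\theta\in\inn I'\}$.

First extend $e_j$ in the $z$-direction along the characteristics.
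Parametrize these in the standard way near $t=-1$, and very slowly
outside the initial straight part of $\zeta_j$, so that we get an
embedding. Next extend in the $s$-direction by the Hamiltonian flow of
a function extending the coordinate $z$, chosen standard near $t=-1$.
For some $\delta>0$ this gives an embedding with the required
properties near the part of the wall on which $|s|\leq\delta$ or
$t\leq-1+\delta$.

Now consider a Hamiltonian $p\,\lambda(t)\mu(s)$, where $\lambda$
vanishes near $t=-1$ but nowhere for $t\geq-1+\delta/2$, and
$\mu\geq0$ vanishes near $s=0$ but nowhere for $|s|\geq\delta/2$. Its
flow preserves $s$, and on the wall it changes only $t$. For the right
sign of $\lambda$ and large time, it pushes the wall into the part
just described. Precomposing with this map gives $\Xi$.

{\bf Step 3. }
In the same way, the flow of a Hamiltonian $p\,\lambda_0(t)$, with
$\lambda_0=0$ near $t=-1$, pushes each wall within itself into the
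open region near $t=-1$ where $\Xi=\id$. Cutting off, we get a
Hamiltonian diffeomorphism $\Phi$ with this property and with compact
support in the domain of $\Xi$. Extend $\Xi\Phi^{-1}\Xi^{-1}$ by the
identity and set
$$
   \Psi:=(\Xi\Phi^{-1}\Xi^{-1})\circ\Phi.
$$
Then $\Psi=\Xi$ near the walls. This gives (i) and (ii). Property
(iii) follows from~\eqref{eq:radius}, since $h$ is constant along the
characteristics of $V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plug}]
{\bf Gluing the base. }
Choose $\theta_1,\dots,\theta_k\in\inn I$ such that the pairs
$\{\theta_j,\theta_j'\}$ are disjoint and unlinked in $S^1$. For small
$\nu>0$ set
$$
   \Lambda:=\{(t,p)\mid t>-1,\ t+p^2/\nu^2<1\},\qquad
   \kappa_j(t,p):=(\theta_j+p,\ t+p^2/\nu^2).
$$
Both $\iota_j$ and $\kappa_j$ pull back $dh\wedge d\theta$ to
$dt\wedge dp$. The sets $D_j:=\iota_j(\Lambda)$ and
$L_j:=\kappa_j(\Lambda)$ are parabolic regions adjacent to the
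boundary circle $\{h=1\}$. They have disjoint closures, and the
closure of $L_j$ lies in $\{\theta\in\inn I\}$.

Let $F$ be obtained from $\A$ by identifying $\iota_j(q)$ with
$\kappa_j(q)$ for all $j$ and $q\in\Lambda$. The frontier of each of
the regions $D_j,L_j$ in $\A$ corresponds to the side $\{h=1\}$ of the
other, which is not in $\A$. So $F$ is a Hausdorff surface with an
area form. It is an annulus with $k$ untwisted and unlinked bands
attached, and hence planar.

{\bf Gluing the hypersurface. }
Remove from $V_1$ the flat pieces
$$
   D_j\times\{|z|<R\}\times\{0\}\qquad\text{and}\qquad
   L_j\times\{|z|>R\}\times\{0\},
$$
and let $\Pi$ be the image of the rest in $F\times\R^2$. Over each
copy of $\Lambda$, the set $\Pi$ consists of the sheet over $L_j$
inside $\Lambda\times\Delta$, and of the sheet over $D_j$ outside.
Both sheets are flat near $\Lambda\times\p\Delta$. Near the frontier
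of $D_j$ or $L_j$ the other sheet is entirely flat, so there $\Pi$
agrees with $V_1$. Thus $\Pi$ is a smooth embedded hypersurface, flat
outside a compact set.

To see that $\Pi$ is a box, take a compactly supported isotopy from
$V_1$ to the flat hypersurface, and let $C\subset\A$ be the projection
of its support. There is an isotopy $\rho_\tau$ of $\A$, with compact
support in $\{\theta\in I\}$, which pushes $C$ off the closures of the
$L_j$ by decreasing $h$. The hypersurfaces $(\rho_\tau\times\id)(V_1)$
can all be glued as above. The last one is flat over the $L_j$, and
it is isotopic to the flat hypersurface over the open subset
$\A\setminus\bigcup\overline{L_j}$ of $F$.

{\bf Matching the jumps. }
A characteristic of $\Pi$ follows characteristics of $V_1$, except for
two kinds of jumps within $\{s=0\}$:
\begin{itemize}
\item a {\em call}, from $(\iota_j(q),-R)$ to $(\kappa_j(q),-R)$;
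\item a {\em return}, from $(\kappa_j(q),R)$ to $(\iota_j(q),R)$.
\end{itemize}
We label either jump by the point $\kappa_j(q)$. Since $\Pi$ is flat
near the closure of the set of jump points, a compact arc contains
finitely many jumps. We read calls and returns as opening and closing
brackets.

We claim that a call and its matching return have the same label, and
that this label is not trapped in $V_1$. By induction, the claim holds
for the pairs enclosed between them. So the arc spanned by each
enclosed pair can be replaced by the segment over a point of some
$D_i$. What remains is a characteristic of $V_1$ which enters at the
label of the call and leaves at the label of the return. As $V_1$ is a
plug, the claim follows. We refer to the replacement of all matched
pairs by segments as {\em reduction}.

{\bf Closed characteristics. }
A closed characteristic of $\Pi$ would give an empty or periodic
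sequence of brackets. In such a sequence the matched pairs have
bounded length, and the unmatched brackets are all of one kind.

If all brackets are matched, reduction yields one of the closed
characteristics $\Psi^{-1}(\gamma_j)$. By
Lemma~\ref{lem:straight}(ii) there is then a matched call with label
$\kappa_j(0,0)=(\theta_j,0)$. This is impossible, because that point
is trapped.

Suppose that there are unmatched calls, and let $y$ and
$y'=\kappa_j(t,p)$ be the labels of two consecutive ones. Reduction
shows that the characteristic of $V_1$ entering at $y$ contains the
segment over $\iota_j(t,p)$. By Lemma~\ref{lem:straight}(iii),
$$
   h(y')=t+p^2/\nu^2\geq t>|h(y)|.
$$
So $h$ increases strictly along the labels, contradicting periodicity.
Unmatched returns are excluded by the same argument in backward time.

{\bf The ends. }
Suppose that a characteristic of $\Pi$ enters at $y$ and leaves at
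$y'$. We regard both as points of $\A\setminus\bigcup L_j$. If there
were an unmatched return, reduction up to the first one would show
that its label is $y$. This contradicts $y\notin\bigcup L_j$.
Likewise, the last unmatched call would have label $y'$. So all
brackets are matched, and reduction shows that $y'=y$ and $h(y)\neq0$.

Hence $\Pi$ is a plug which traps the points of
$\A\setminus\bigcup L_j$ with $h=0$. A compact planar surface with an
area form admits an area preserving embedding into $\R^2$. Applying
this to a large compact subsurface of $F$ and extending flatly, we
obtain a plug over $\R^2$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We need one more preparation. Discs as in the next lemma are familiar
from the theory of flow spines~\cite{Ish}.

\begin{lemma}\label{lem:disc}
A Hamiltonian structure on a closed connected oriented $3$-manifold
has a section consisting of a single disc $E$. Every compact
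transverse disc lies in the interior of transverse discs of
arbitrarily large area.
\end{lemma}

\begin{proof}
Take finitely many transverse discs whose interiors meet all
characteristics. We make them disjoint one at a time: cover the next
disc by small discs, and slide these along the flow by distinct small
times so that they miss the previous ones. Then join the resulting
discs in a chain by disjoint generic arcs. These arcs are nowhere
tangent to the characteristics, so they can be thickened to thin
transverse bands. This gives $E$.

A flow box contains embedded transverse discs of arbitrarily large
area, namely helicoidal ramps with many turns. For the second
statement, add a collar to the given disc and join it by a band to
such a ramp in a flow box disjoint from it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
{\bf The new return map. }
Choose a piecewise embedding $e:\Sigma\to\R^2$, with image $X$. By
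Lemma~\ref{lem:disc} there is a section $E\subset M$ which we can
identify, preserving area, with a round disc containing $X$. Let $P$
be its first return map.

Cut $E\setminus X$ into finitely many polygons $A_i$, each of which
has a translate in $X$. Let $\tau_i$ exchange $A_i$ with that
translate. Extend $efe^{-1}$ by the identity and put
$$
   \hat f:=efe^{-1}\circ\tau_1\circ\dots\circ\tau_m.
$$
Each $\tau_i$ inserts the points of $A_i$ into orbits through $X$. So
every orbit of $\hat f$ in $E$ reaches $X$ in bounded time, and the
first return map to $X$ is $efe^{-1}$. Lemma~\ref{lem:index} gives
$$
   \ind(\hat f)=\ind(f)+\sg(E)-\sg(\Sigma)=0.
$$
By Proposition~\ref{prop:return} we also have $\ind(P)=0$. Hence
$P^{-1}\hat f$, extended by the identity, belongs to $\GG(D)$ for some
open round disc $D\supset E$.

{\bf Inserting the box. }
By Lemma~\ref{lem:disc} the embedding $E\subset M$ extends to a
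transverse area preserving embedding of $\overline D$. It extends
further to a symplectic embedding of
$\overline D\times[0,1]\times[-s_0,s_0]$ into $W$, for some $s_0>0$,
under which $M$ corresponds to $\{s=0\}$ and $E$ lies in $\{z=0\}$.

Only now do we choose $\eps>0$, as small as we like. By
Theorem~\ref{thm:zero} the map $P^{-1}\hat f$ is represented by a word
$w$ in $D$ of size less than $\eps$. There is a compact thin set
$Z\subset D$ such that for $y\notin Z$ the point $w(y)$ is defined and
\begin{equation}\label{eq:new}
\begin{cases}
   w(y)=y & \text{if }y\notin E,\\
   w(y)\in E\ \text{ and }\ P(w(y))=\hat f(y) & \text{if }y\in E.
\end{cases}
\end{equation}
We include in $Z$ the exceptional sets arising in the construction of
$e$ and $\hat f$. Cover $Z$ by finitely many embedded circles in $D$,
and precede $w$ by the slips with these circles and with $a=0$. This
does not change the size, and the new word is undefined on $Z$.

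Let $M'$ be obtained from $M$ by inserting the box which
Proposition~\ref{prop:box} associates to this word. Since the chart
was fixed before $\eps$, the isotopy from $M$ to $M'$ is arbitrarily
$C^0$-small.

{\bf The characteristics of $M'$. }
Call a characteristic {\em regular} if each of its passages through
the box begins at $z=0$ and ends at $z=1$. By
Proposition~\ref{prop:box}(ii), almost all characteristics are
regular, and so are all but finitely many closed ones. A regular
characteristic never enters the box at a point of $Z$.
By~\eqref{eq:new} its passages over $D\setminus E$ do not alter its
course. Since $E$ is a section of $M$, it therefore meets $E$. After
meeting $E$ at $y$, it next meets $E$ at $P(w(y))=\hat f(y)$.

This proves (i). It also shows that distinct regular closed
characteristics give distinct periodic orbits of $f$, which proves
(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
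We may assume that $M$ is connected. Theorem~\ref{thm:universal},
applied to a minimal translation of $T^2$, gives a $C^0$-small isotopy
to a hypersurface $M'$ with finitely many closed characteristics.
Choose a point on each of them, and disjoint small symplectic charts
around these points in which $M'$ is flat.

Dilations of $\R^4$ preserve characteristics. So we can insert in each
chart an arbitrarily small copy of the plug of
Proposition~\ref{prop:plug}, placed so that the closed characteristic
enters it at a trapped point. The resulting hypersurface $M''$ is
obtained from $M'$ by a $C^0$-small isotopy.

A closed characteristic of $M''$ cannot lie inside one of the plugs.
Whenever it enters a plug, it leaves at the same point. Straightening
these passages, we would get a closed characteristic of $M'$ which
avoids all trapped points, and by construction there is none. So $M''$
has no closed characteristics.
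\end{proof}

\end{document}
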